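# Disproof of the Bergeron–Préville-Ratelle conjecture on Tamari intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergeron and Préville-Ratelle conjectured that the intervals of the $m$-Tamari lattices describe the diagonal harmonics in three sets of $n$ variables. We show that the graded conjecture fails for every $m\ge1$ and all large $n$, and that even the conjectured dimensions are wrong for large $m$.

## Introduction

The oriented edges of the Stasheff polytope generate the Tamari order (cf. [L]), and the intervals of this order index the vertices of its cellular diagonal [MTTV]. Chapoton counted these intervals [C]. Haiman had earlier guessed the same numbers for the alternating diagonal harmonics in three sets of variables [H1].

Bergeron and Préville-Ratelle [BP] turned this coincidence into a graded conjecture, depending on an integer $m\geq1$, in which an interval is weighted by the length of its longest chain. It is the trivariate analogue of the theorems known for two sets of variables [H2, CM]. The enumerative formulas that it predicts for intervals were proved in [BFP, BCP]. We prove that the algebraic statement is false, in two ways:

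- the grading is wrong for every $m$, including the classical case $m=1$;
- for large $m$ the dimension itself is wrong: it is at least $m^{(3-\varepsilon)n}$, while the number of intervals is at most $(6(m+1)^2)^n$.

For the first point we compare two averages. An alternating polynomial in $n$ points of 3-space has degree at least a constant times $n^{4/3}$, whereas the longest chain of a random interval has mean length $O(n^{5/4})$. For the second point we use families of smoothable schemes supported at one point whose dimension is close to $3n$. The conjecture leaves room for only $2n-2$.

The functional equation used below and its solution at $q=1$ come from [BFP]. The inversion statistic is that of Pons [P], and we use the kernel method as in [BJ]. The relation between alternants and Hilbert schemes is due to Haiman (cf. [H2], and [ES] in any dimension). The families of schemes are Iarrobino's compressed algebras [I].

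**Convention.** Algebras are over $\mathbf C$. We put $B=\mathbf C[\xi_1,\xi_2,\xi_3]$ and denote by $R_n=B^{\otimes n}$ the ring of polynomials in $n$ points $p_1,\dots,p_n$ of $\mathbf C^3$. The *first degree* of a monomial is its total degree in the first coordinates of these points.

## 1. The conjecture and its failure

Let $Y_N$ be the set of planar binary trees with $N$ internal vertices, numbered from left to right. As in [L], let $a_i$ and $b_i$ be the numbers of leaves to the left and to the right of the $i$th vertex. The points $(a_1b_1,\dots,a_Nb_N)$ are the vertices of the Stasheff polytope. The Tamari order is generated by the rotations $(UV)W\to U(VW)$. By [HT], one has $\alpha\le\beta$ if and only if $b_i(\alpha)\le b_i(\beta)$ for all $i$.

The *$m$-Tamari lattice* is the upper set
$$Y_n^{(m)}=\{\alpha\in Y_{mn}: b_i(\alpha)\ge2\text{ whenever }m\nmid i\}$$
(cf. [BFP] for the equivalence with the definition of [BP]). By [C, BFP] its number of intervals is
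$$I_m(n)=\frac{m+1}{n(mn+1)}\binom{(m+1)^2n+m}{n-1}.$$
We denote by $d(\alpha,\beta)$ the length of the longest chain from $\alpha$ to $\beta$.

The symmetric group $S_n$ acts on $R_n$ by permuting the points. Let $\Lambda=\Lambda_n$ be the ring of invariants and $\Lambda_+$ its ideal of elements without constant term. Let $A=A_n$ be the $\Lambda$-module of alternating polynomials, and $A^m$ the span of the products of $m$ elements of $A$. The space of higher trivariate harmonics of [BP] is
$$\mathcal H_n^{(m)}=A^{m-1}R_n/\Lambda_+A^{m-1}R_n,$$
with the action twisted by the $(m-1)$th power of the sign. Its alternating part is the finite-dimensional space
$$W_n^{(m)}=A^m/\Lambda_+A^m .$$
For $m=1$ these are the usual diagonal coinvariants and their alternating part.

The conjecture of [BP] gives a formula for the graded character of $\mathcal H_n^{(m)}$. It contains the following assertions.

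**(A)** The dimension of the part of $W_n^{(m)}$ of first degree $k$ is the number of intervals $\alpha\le\beta$ in $Y_n^{(m)}$ with $d(\alpha,\beta)=k$.

**(B)** One has $\dim W_n^{(m)}=I_m(n)$ and $\dim\mathcal H_n^{(m)}=(m+1)^n(mn+1)^{n-2}$.

**Example: $n=3$, $m=1$.** The thirteen intervals of the pentagon give the polynomial $5+5q+2q^2+q^3$. As a representation of $GL_3$, the space $W_3^{(1)}$ is $\mathrm{Sym}^3\mathbf C^3\oplus\bigwedge^2\mathbf C^3$. It gives $(4+3q+2q^2+q^3)+(1+2q)$, in agreement with (A).

**1.1 Theorem.** *Fix $m\ge1$. The mean first degree of a homogeneous basis of $W_n^{(m)}$ is at least*
$$mn\Big(\tfrac14(6n)^{1/3}-\tfrac23\Big).$$
*The mean of $d(\alpha,\beta)$ over the intervals of $Y_n^{(m)}$ is $O(n^{5/4})$. Hence* (A) *is false for all sufficiently large $n$. For $m=1$ it is false for every $n\ge10^{14}$.*

**1.2 Theorem.** *One has $\dim W_{40}^{(m)}\ge\binom{m+80}{80}$. Moreover, for every $\varepsilon>0$ there are $m_0$ and $n_0$ such that*
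$$\dim W_n^{(m)}\ge m^{(3-\varepsilon)n}\qquad\text{for all }m\ge m_0,\ n\ge n_0 .$$
*Hence, for $n=40$ and for every sufficiently large $n$, both formulas of* (B) *are false when $m$ is large.*

Sections 2 and 3 contain the two proofs, which are independent of each other.

## 2. Degree of an alternant and length of an interval

**2.1 Lemma.** *The mean first degree of a homogeneous basis of $W_n^{(m)}$ is at least $mn\big(\frac14(6n)^{1/3}-\frac23\big)$.*

*Proof.* In a monomial of an alternating polynomial, the points $p_1,\dots,p_n$ carry $n$ distinct exponent vectors in $\mathbf N^3$. The number of vectors with coordinate sum at most $k$ is $\binom{k+3}3\le(k+2)^3/6$. So the $j$th smallest of the $n$ sums is at least $(6j)^{1/3}-2$. Summing over $j$, we find that the monomial has total degree at least $\frac34(6n)^{1/3}n-2n$.

A monomial occurring in $A^m$ has at least $m$ times this degree. Permuting the coordinates of $\mathbf C^3$ acts on $W_n^{(m)}$ and permutes its three gradings. Hence the mean first degree is one third of the mean total degree. $\square$

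**2.2 Recall on inversions.** Put $r_i=i+b_i-1$. The right subtree of the vertex $i$ consists of the vertices $i+1,\dots,r_i$. This identifies $Y_N$ with the set of sequences satisfying
$$i\le r_i\le N,\qquad i<k\le r_i\ \Rightarrow\ r_k\le r_i .$$
A rotation changes exactly one term: it replaces some $r_i$ by $r_j$, where $j=r_i+1$.

An *inversion* of an interval $\alpha\le\beta$ is a pair $(i,j)$ such that
$$i<j\le r_i(\beta)\qquad\text{and}\qquad r_k(\alpha)<j\ \text{ for all }k\text{ with }i\le k<j$$
(cf. [P]). Let $D(\alpha,\beta)$ be the number of inversions. It is known that $D=d$, but we only need one inequality.

**2.3 Lemma.** *One has $d(\alpha,\beta)\le D(\alpha,\beta)$.*

*Proof.* Let $\alpha\to\alpha'$ be a rotation with $\alpha'\le\beta$, and suppose that it changes $r_i$. Every inversion of $(\alpha',\beta)$ is an inversion of $(\alpha,\beta)$. The pair $(i,r_i(\alpha)+1)$ is an inversion of $(\alpha,\beta)$ but not of $(\alpha',\beta)$. So $D$ decreases strictly at each step of a chain ending at $\beta$. $\square$

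Call $j$ a *root* of $\alpha$ if $r_k(\alpha)<j$ for all $k<j$, and let $\rho(\alpha)$ be the number of roots. We fix $m$ and put
$$F(x)=\sum_{n\ge0}\ \sum_{\alpha\le\beta\text{ in }Y_n^{(m)}}t^n\,x^{\rho(\alpha)+1}q^{D(\alpha,\beta)},\qquad \Delta S(x)=\frac{S(x)-S(1)}{x-1}.$$
The following equation appears in [BFP]. We include a proof for the statistic $D$.

**2.4 Lemma.** *Define $F_0=F$ and $F_j(x)=F(x)\cdot(\Delta F_{j-1})(qx)$ for $1\le j\le m$. Then $F=x+txF_m$.*

*Proof.* For $0\le j\le m$, let $\mathcal I_j$ be the set of intervals $\alpha\le\beta$ in $Y_{j+mn}$, for $n\ge0$, such that $b_i(\alpha)\ge2$ whenever $i\not\equiv j \pmod m$. Let $f_j$ be its generating series for the weight $t^nx^{\rho(\alpha)}q^{D(\alpha,\beta)}$. We have $F=xf_0$ and $f_0=1+tf_m$. So it suffices to show that $f_j=F_j$ for $j\ge1$.

Take $(\alpha,\beta)\in\mathcal I_j$ of size $N$ and put $e=r_1(\beta)$. Then $b_e(\alpha)=b_e(\beta)=1$, so $e\equiv j\pmod m$. Restricting the sequences $r$ to $[2,e]$ and to $[e+1,N]$ gives two intervals
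$$(\alpha',\beta')\in\mathcal I_{j-1},\qquad(\alpha'',\beta'')\in\mathcal I_0 ,$$
which can be arbitrary.

The only remaining datum is $r_1(\alpha)$. It equals $1$, or $r_k(\alpha)$ for some root $k$ of $\alpha'$. It is therefore determined by the number $h$ of roots of $\alpha'$ which exceed it. The possible values are $0\le h\le\rho(\alpha')$ if $j=1$, and $0\le h<\rho(\alpha')$ if $j>1$. Moreover
$$\rho(\alpha)=1+h+\rho(\alpha''),\qquad D(\alpha,\beta)=h+D(\alpha',\beta')+D(\alpha'',\beta'').$$
Summing over $h$ gives $f_1=F\cdot(\Delta F)(qx)$, and $f_j=F\cdot(\Delta f_{j-1})(qx)$ for $j>1$. $\square$

**2.5 Recall on the solution at $q=1$.** Put $H=F/(x-1)$ and $\kappa=(1-z)^{m+2}$. It is proved in [BFP] that, for $q=1$, the substitution
$$t=z\kappa^m,\qquad x=\frac{1+u}{(1+zu)^{m+1}}\qquad\text{gives}\qquad H=\frac{(1+u)(1+zu)}{\kappa u}.\tag{1}$$
Here $u=0$ corresponds to $x=1$.

The function $t(z)$ increases on $[0,z_c]$, where $z_c=(m+1)^{-2}$, and its derivative has a simple zero at $z_c$. Put $t_c=t(z_c)$. By Stirling's formula, $I_m(n)\sim c\,n^{-5/2}t_c^{-n}$ with $c>0$.

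We shall use the variables
$$s=\sqrt z,\qquad w=su,\qquad s_c=\frac1{m+1},\qquad w_*=\frac{1-(m+1)s^2}{ms}.$$
One has $w_*>1$ for $0<s<s_c$, and $w_*=1$ for $s=s_c$. From (1) we get
$$H=\frac{s(w+w^{-1})+1+s^2}{\kappa},\qquad 
\partial_xH=\frac{s\,(1+sw)^{m+2}}{m\kappa w^2}\cdot\frac{w^2-1}{w_*-w}.\tag{2}$$
Finally we put
$$\Psi(w)=w^m(1+sw)^{m+2}-(s+w)^{m+2}.$$

**2.6 Lemma.** *For $0<s<s_c$ the polynomial $\Psi$ has exactly $m$ roots $w_1,\dots,w_m$ in the open unit disc, and they are simple. When $s\to s_c$, one of them, say $w_1$, tends to $1$ through real values and is analytic in $\sqrt{s_c-s}$. The others are analytic in $s$ and tend to distinct points of the open disc.*

*Proof.* The polynomial $\Psi$ has degree $2m+2$. Its roots are stable under $w\mapsto1/w$ and include $\pm1$. They are the solutions of $g(w)=1$, where
$$g(w)=w^{-m}\Big(\frac{s+w}{1+sw}\Big)^{m+2},\qquad 
\frac{g'}{g}=-\frac{ms\,(w^2-2w_*w+1)}{w(s+w)(1+sw)} .$$
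Let $s\le s_c$. The function $g$ maps the unit circle to itself with degree $2$, and the formula for $g'/g$ shows that its argument is strictly increasing. So $\pm1$ are the only roots on the circle.

Suppose $s<s_c$. The roots $\pm1$ are simple, so $m$ roots lie inside the disc. A multiple root inside would be the zero $w_0\in(0,1)$ of $w^2-2w_*w+1$. But $g$ increases on $[w_0,1]$, so $g(w_0)<g(1)=1$. Hence all the roots are simple.

Suppose $s=s_c$. Then $1$ is a triple root and the other roots are simple. For $s$ slightly smaller, the three roots near $1$ are $1$, $w_1$ and $1/w_1$. They are stable under conjugation and $|w_1|<1$, so $w_1$ is real. It is a root of a quadratic factor whose coefficients are analytic in $s$. $\square$

The series that we want to estimate is
$$G(t)=\partial_qF(1)\big|_{q=1}=\sum_n g_nt^n,$$
where $g_n$ is the sum of $D$ over the intervals of $Y_n^{(m)}$. Since $g_n\le(mn)^2I_m(n)$, it converges for $|t|<t_c$. At $q=1$ put
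$$E=\sum_{j=1}^mH^{m-j}E_j,\qquad E_j=xF\,\partial_x(\Delta F_{j-1})=xH\,(\partial_xF_{j-1}-\Delta F_{j-1}).$$

**2.7 Proposition.** *For $0<s<s_c$ one has*
$$G(t)=\sum_{i=1}^m\frac{E(w_i)}{H(w_i)\prod_{k\ne i}\big(H(w_i)-H(w_k)\big)}.\tag{3}$$
*The right-hand side stays bounded when $s\to s_c$.*

*Proof.* We first examine the right-hand side. At $q=1$ we have $F_j=H\,(F_{j-1}-F_{j-1}(1))$. By induction and (1), each $F_j$ lies in $\mathbf Q[z,u,(1-z)^{-1},(1+zu)^{-1}]$. Hence each $F_j(1)$ lies in $\mathbf Q[z,(1-z)^{-1}]$. It follows that $E$ is a polynomial in $x$, $H$, $(x-1)^{-1}$ and $\partial_xH$ with coefficients in this last ring.

Let $0<s\le s_c$ and $0<|w|\le1$. Then $x$ is finite. Also $x\ne1$, because
$$\Big|\frac{(1+zu)^{m+1}-1}{u}\Big|\le s\big((1+s)^{m+1}-1\big)\le\frac{e-1}2<1 .$$
The points $0$ and $-s$ are not roots of $\Psi$, so the values $H(w_i)$ are finite and nonzero. They are distinct by (2). By Lemma 2.6 all this remains true in the limit $s=s_c$.

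The only other possible pole comes from the factor $(w^2-1)/(w_*-w)$ in (2), at the root $w_1$. Since $0<w_1<1\le w_*$ for $s$ near $s_c$, this factor is at most $2$ in absolute value. So the right-hand side of (3) is analytic on $(0,s_c)$ and bounded near $s_c$. It now suffices to prove (3) for small $s$.

Expanding the definition of $F_j$ at $q=1$ gives
$$F_j=H\,(F_{j-1}-F_{j-1}(1))+(q-1)E_j+O((q-1)^2),$$
where $H$ and the $F_j$ now depend on $q$. Put $c_j=F_{m-j}(1)$ and
$$P(x,H)=(x-1)H-x-tx\Big((x-1)H^{m+1}-\sum_{j=1}^mc_jH^j\Big).$$
Lemma 2.4 becomes
$$P(x,H)=(q-1)\,txE+O((q-1)^2).$$
Denote by a dot the derivative in $q$ at $q=1$. We obtain
$$P_H\,\dot H+tx\sum_{j=1}^m\dot c_jH^j=txE,\qquad\text{with }\dot c_m=G.\tag{4}$$

As a polynomial in $x$, $P$ is quadratic, with leading coefficient $-tH^{m+1}$ and constant term $-H$. So on the curve (1), where $P=0$, we have
$$P_x=\frac Hx-tH^{m+1}x=\frac{\Psi(w)}{\kappa\,s^m u^{m+1}} .$$
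On this curve $P_x+P_H\,\partial_xH=0$, and $\partial_xH\neq0$ at $w_i$ by (2). Hence $P_H$ vanishes at each $w_i$.

When $s\to0$, the numbers $u_i=w_i/s$ are the $m$ roots of $u^m(1+zu)^{m+2}=z(1+u)^{m+2}$ which tend to $0$. Thus $x(u_i)\to1$. All our series converge for $|x|\le2$ and small $t$, so we may substitute $u_i$ in (4). This gives
$$\sum_{j=1}^m\dot c_jH(w_i)^{j-1}=E(w_i)/H(w_i),\qquad i=1,\dots,m.$$
Lagrange interpolation yields (3) for the leading coefficient $\dot c_m$. $\square$

**2.8 Proposition.** *One has $g_n/I_m(n)=O(n^{5/4})$.*

*Proof.* By (3) the function $G$ is algebraic. By Lemma 2.6 it is meromorphic in $\sigma=\sqrt{s_c-s}$ near $\sigma=0$. It is bounded there, hence analytic. Now $t_c-t$ vanishes to order exactly $4$ in $\sigma$. Therefore
$$G'(t)=O\big((t_c-t)^{-3/4}\big)$$
as $t$ increases to $t_c$.

The coefficients of $G'$ are nonnegative, so $|G'(t)|\le G'(|t|)$. Thus, at each of the finitely many singularities of $G'$ on the circle $|t|=t_c$, the Puiseux expansion has all its exponents at least $-3/4$. Singularity analysis of algebraic functions [FS, Theorem VII.8] then gives $ng_n=O(n^{-1/4}t_c^{-n})$. We conclude with $I_m(n)\sim c\,n^{-5/2}t_c^{-n}$. $\square$

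**2.9 The case $m=1$.** Write $z=y(1-y)$, so that
$$C(z)=\frac1{1-y}=\sum_k C_kz^k$$
is the Catalan series. The small root of $\Psi$ corresponds to $u=y/(1-y)^2$. At this root, (1) and (2) give
$$x=\frac1{1-z},\qquad H=\frac1{z(1-z)},\qquad\partial_xH=-\frac1{yz}.$$
Since $F(1)=(1-2z)/(1-z)^3$, we get $\Delta F=(1-z)^{-2}$ and $\partial_xF=C(z)/(1-z)$ there. Formula (3) reads $G=x(\partial_xF-\Delta F)$, that is,
$$G=\frac{C(z)}{(1-z)^2}-\frac1{(1-z)^3}=t^2+12\,t^3+117\,t^4+\cdots,\qquad t=z(1-z)^3 .$$
The coefficient $12$ agrees with the example of section 1.

The coefficient of $z^k$ in $G$ is
$$\gamma_k=\sum_{j=0}^{k-2}(j+1)(C_{k-j}-1).$$
Since $C_{i+1}\ge2C_i$ for $i\ge1$, we have
$$\gamma_k\le4C_k\le\frac{4^{k+1}}{\sqrt\pi\,k^{3/2}}.$$
By Lagrange inversion, $g_n=\sum_{k=2}^n\gamma_k\frac kn\binom{4n-k-1}{n-k}$. Moreover
$$\binom{4n-k-1}{n-k}\le\binom{4n}n\prod_{i<k}\frac{n-i}{4n-i}\le\binom{4n}n4^{-k}e^{-3k(k-1)/(8n)} .$$
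Comparing the sum with an integral, we find
$$g_n\le\frac4{n\sqrt\pi}\binom{4n}n\int_0^\infty v^{-1/2}e^{-3v^2/(8n)}\,dv
=\frac{2\,\Gamma(1/4)}{n\sqrt\pi}\Big(\frac{8n}3\Big)^{1/4}\binom{4n}n .$$
The last expression is less than $5.23\,n^{-3/4}\binom{4n}n$. On the other hand
$$I_1(n)=\frac{2(4n+1)}{(n+1)(3n+1)(3n+2)}\binom{4n}n\ge\frac{8e^{-2/n}}{9n^2}\binom{4n}n .$$
Hence $g_n/I_1(n)\le6n^{5/4}$ for $n\ge200$.

*Proof of Theorem 1.1.* The first estimate is Lemma 2.1. The second follows from Lemma 2.3 and Proposition 2.8. Assertion (A) would make the two means equal, which is impossible for large $n$ because $4/3>5/4$. For $m=1$ we use 2.9 and the inequality
$$6n^{1/4}<\tfrac14(6n)^{1/3}-\tfrac23,$$
valid for $n\ge10^{14}$. $\square$

## 3. Alternants and schemes supported at one point

Let $X_n$ be the set of ideals $I\subset B$ of colength $n$ which are supported at the origin and are *smoothable*. This means that they are limits, in the Hilbert scheme, of ideals of $n$ distinct points.

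**3.1 Lemma.** *If $\dim X_n\ge\delta$, then $\dim W_n^{(m)}\ge\binom{m+\delta}\delta$.*

*Proof.* For a sequence $S=(f_1,\dots,f_n)$ of monomials of $B$, put
$$\Delta_S=\det\big(f_i(p_j)\big),\qquad\pi_S(I)=f_1\wedge\dots\wedge f_n\in\textstyle\bigwedge^n(B/I).$$
The determinants $\Delta_S$ span $A$. The Plücker coordinates $\pi_S$ embed $X_n$ in a projective space. Only finitely many of them are nonzero on $X_n$, because each $I\in X_n$ contains all the monomials of degree $n$.

Let $Q$ be a form of degree $m$ in variables indexed by the sequences $S$, and suppose that $Q(\Delta)\in\Lambda_+A^m$. Write
$$Q(\Delta)=\sum_j\lambda_jQ_j(\Delta),$$
with $\lambda_j\in\Lambda_+$ and the $Q_j$ forms of degree $m$. We claim that $Q(\pi)$ vanishes on $X_n$.

Let $I\in X_n$ and choose $S_0$ with $\pi_{S_0}(I)\ne0$. The ratios $\pi_S/\pi_{S_0}$ are regular near $I$ on the Hilbert scheme. At an ideal of $n$ distinct points they are equal to $\Delta_S/\Delta_{S_0}$. Divide the identity above by $\Delta_{S_0}^m$, and let such an ideal tend to $I$. The points tend to the origin, so each $\lambda_j$ tends to $0$. This proves the claim.

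Therefore $W_n^{(m)}$ surjects onto the degree $m$ part of the homogeneous coordinate ring of $X_n$. This ring contains $\delta+1$ algebraically independent linear forms, whence the bound. $\square$

**3.2 Recall on Gorenstein algebras.** Let $B$ act by differentiation on a second polynomial ring $B'$ in three variables. For $f\in B'$ nonzero, Macaulay duality says that $B/\mathrm{Ann}(f)$ is a Gorenstein algebra supported at the origin, of dimension $\dim Bf$. It also says that $Bf$ is the set of polynomials killed by $\mathrm{Ann}(f)$.

We use one further theorem: *every finite Gorenstein subscheme of $\mathbf C^3$ is smoothable* (cf. [K, CN]). The following parameter count is classical (cf. [I]).

**3.3 Lemma.** *For $r\ge1$ and $\nu=2\binom{r+3}3$ one has*
$$\dim X_\nu\ge\binom{2r+4}3-\nu=\Big(3-\frac6{r+3}\Big)\nu .$$

*Proof.* Let $f\in B'$ have degree at most $2r+1$. Its derivatives of order at most $r$ span a space of dimension at most $\binom{r+3}3$. Its other derivatives have degree at most $r$. So $\dim Bf\le\nu$.

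This bound is attained. Take $f=\sum_i\ell_i^{2r+1}$, with $\binom{r+2}2$ generic linear forms $\ell_i$. The powers $\ell_i^r$ form a basis of $B'_r$. Hence the map $B_j\to B'_{2r+1-j}$, $g\mapsto gf$, is injective for $j\le r$. Its transpose is the corresponding map $B_{2r+1-j}\to B'_j$, which is therefore surjective. Thus $\dim Bf=\nu$.

It follows that $\dim Bf=\nu$ on a dense open subset of the space of polynomials of degree at most $2r+1$. This space has dimension $\binom{2r+4}3$. By 3.2, the map $f\mapsto\mathrm{Ann}(f)$ is a morphism from this open subset to $X_\nu$. The fibre through $f$ lies in $Bf$, so it has dimension at most $\nu$. $\square$

**3.4 Lemma.** *One has $\dim W_{n+n'}^{(m)}\ge\dim W_n^{(m)}\cdot\dim W_{n'}^{(m)}$.*

*Proof.* Let $p$ be the configuration with $n$ points at the origin followed by $n'$ points at some $v\ne0$. Let $\mathfrak n$ be its maximal ideal in $\Lambda_n\otimes\Lambda_{n'}$. Put $M=A_n\otimes A_{n'}$, which contains $A_{n+n'}$. By translation invariance,
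$$\dim M^m/\mathfrak nM^m=\dim W_n^{(m)}\cdot\dim W_{n'}^{(m)}.$$

We claim that $A_{n+n'}\to M/\mathfrak nM$ is onto. The point $p$ is the only zero of $\mathfrak nR_{n+n'}$. Also $\mathfrak nR_{n+n'}\cap M=\mathfrak nM$, by projection onto an isotypic component of $S_n\times S_{n'}$. So any element of $M$ which vanishes to sufficiently high order at $p$ lies in $\mathfrak nM$.

Choose $\theta\in\Lambda_n\otimes\Lambda_{n'}$ equal to $1$ at $p$ and vanishing to this order at the other points of the orbit $S_{n+n'}p$. For $h\in M$, take the signed sum of the transforms of $\theta h$ over the cosets of $S_n\times S_{n'}$. This sum lies in $A_{n+n'}$ and is congruent to $h$ modulo $\mathfrak nM$. The claim follows.

Hence $A_{n+n'}^m\to M^m/\mathfrak nM^m$ is onto. The ring $\Lambda_{n+n'}$ acts on the target by scalars. By the graded Nakayama lemma, the source is generated over this ring by $\dim W_{n+n'}^{(m)}$ elements. Their images span the target. $\square$

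*Proof of Theorem 1.2.* For $r=3$, Lemma 3.3 gives $\dim X_{40}\ge80$. The first assertion follows from Lemma 3.1.

Let $0<\varepsilon<1$, and choose $r$ with $6/(r+3)\le\varepsilon/3$. By Lemmas 3.1 and 3.3,
$$\dim W_\nu^{(m)}\ge m^{(3-2\varepsilon/3)\nu}$$
for all $m$ beyond some $m_0$. By Lemma 3.4, for $n\ge9\nu/\varepsilon$ we then have
$$\dim W_n^{(m)}\ge m^{(3-2\varepsilon/3)(n-\nu)}\ge m^{(3-\varepsilon)n}.$$

For fixed $n$, both expressions in (B) are $O(m^{2n-2})$, whereas $\dim\mathcal H_n^{(m)}\ge\dim W_n^{(m)}$. We have $80>2\cdot40-2$ and $(3-\varepsilon)n>2n-2$. So both formulas fail for large $m$. $\square$

**3.5 The exponent.** The number $3$ in Theorem 1.2 cannot be increased. Indeed, for fixed $n$ the module $A^m$ is generated in degrees $O(m)$, so $\dim W_n^{(m)}=O(m^{3n})$. On the other hand $I_m(n)\le(6(m+1)^2)^n$. So, for each fixed large $m$, the number of intervals is too small by a factor exponential in $n$.

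**3.6 What remains open.** The results above do not decide (B) for small $m$. In particular they do not decide Haiman's two formulas for $m=1$. Theorem 1.1 shows that, if the Tamari intervals do index a homogeneous basis of $W_n^{(1)}$, then the first degree must be given by a statistic whose mean is at least of order $n^{4/3}$. The longest chain is not such a statistic.
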